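\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\spec}{\operatorname{spec}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Heat smoothing and discrete Riesz transforms]{Failure of the heat-smoothing conjecture and dimension-dependent estimates of the discrete Riesz transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove the heat-smoothing conjecture of Mendel and Naor, already for real-valued functions. For every $1<p<2$ and every large $k$ there are nonzero real functions $f,g$ on a Hamming cube, with spectrum in $[k,2k]$, such that
$$\|\Delta f\|_p\le \frac{C_p\,k}{\log^2k}\|f\|_p,\qquad \|\Delta g\|_p\ge c_p\,k\log^2k\,\|g\|_p .$$
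The same holds in Gauss space, which disproves the Bernstein--Markov conjecture of Eskenazis and Ivanisvili. It also follows that Bernstein's inequalities on $\mathbb Z^d$ and $\mathbb R^d$ are not dimension-free. For functions with values in quotients of $\ell^p$, $p\ne2$, we find the optimal orders $k^{1\mp\theta_p}$, where $\theta_p=\frac2\pi\arcsin|1-\frac2p|$. For the same spaces and $p>2$, the best constant in the discrete Riesz inequality $\|\Delta^{1/2}f\|_p\le K\|\nabla f\|_p$ on the $d$-dimensional cube has order $d^{\frac{p-2}{4(p-1)}}$. Thus this inequality is not dimension-free for all UMD spaces.
\end{abstract}
\maketitle

\section{Introduction}

The Riesz transforms $\partial_j\Delta^{-1/2}$, $j=1,\dots,d$, compare the gradient on $\mathbb R^d$ with the square root of the Laplacian. (All Laplacians in this paper are nonnegative.) Stein \cite{St} proved that
\begin{equation}\label{stein}
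\|\nabla f\|_p\asymp\|\Delta^{1/2}f\|_p,\qquad 1<p<\infty,
\end{equation}
with constants independent of $d$. Meyer \cite{Me} proved the same estimate for the standard Gaussian measure $\gamma_d$ and the operator $L=-\sum_j\partial_j^2+x\cdot\nabla$. The method of Pisier \cite{Pi} gives both results for functions with values in any UMD space.

Ba\~nuelos, Kim and Kwa\'snicki \cite{BKK} conjectured that restricting the Riesz kernel to $\mathbb Z^d$ does not change its norm. Shao, Tang and Xu \cite{STX} showed that the discrete norm in fact grows super-exponentially with $d$, and Tang and Xu \cite{TX} treated the second-order transforms. The growth in \cite{STX} comes from the size of the kernel at the lattice points next to the origin. It does not settle the broader question behind the conjecture: which consequences of Plancherel's theorem hold for the discrete gradient and Laplacian in $\ell^p$, with constants independent of the dimension?

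The basic case is that of $2$-periodic functions on $\mathbb Z^d$, that is, of functions on the cube $\Omega_d=\{-1,1\}^d$ with the uniform probability measure. Let $x^{(j)}$ be $x$ with its $j$th sign reversed. For a function $f$ with values in a Banach space, put
$$D_jf(x)=\frac{f(x)-f(x^{(j)})}2,\qquad \Delta=\sum_{j=1}^dD_j,\qquad \nabla f(x,\delta)=\sum_{j=1}^d\delta_jD_jf(x).$$
The norm of $\nabla f$ is taken on $\Omega_d\times\Omega_d$. The Walsh functions $w_A=\prod_{j\in A}x_j$ satisfy $\Delta w_A=|A|w_A$. We write $\spec f\subset J$ if $f$ is a finite sum of eigenfunctions with eigenvalues in $J$. For scalar $f$ and $p=2$, the following inequalities hold with constant one:
\begin{align}
\|\Delta^{1/2}f\|_p&\le K\|\nabla f\|_p,\label{riesz}\\
\|\Delta f\|_p&\ge c\,k\|f\|_p\qquad\text{if }\spec f\subset[k,\infty),\label{tail}\\
\|\Delta f\|_p&\le C\,k\|f\|_p\qquad\text{if }\spec f\subset[0,k].\label{bern}
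\end{align}

Lust-Piquard \cite{LP1,LP2} proved \eqref{riesz} for scalar functions and all $1<p<\infty$, with $K$ independent of $d$, on $\Omega_d$ and on $\mathbb Z^d$. Her argument is noncommutative. Domelevo, Ivanisvili, Petermichl and Volberg \cite{DIPV} recently gave a commutative proof of her opposite estimate for $p\ge2$. Vector-valued versions are studied in \cite{IV}, and in view of \cite{Pi} it is natural to ask whether \eqref{riesz} is dimension-free for every UMD space.

Inequality \eqref{tail} arose in the construction of super-expanders by Mendel and Naor \cite{MN}. For a $K$-convex target, $1<p<\infty$ and $\spec f\subset[k,\infty)$, they proved $\|e^{-t\Delta}f\|_p\le Ce^{-ck\min(t,t^B)}\|f\|_p$ for some $B>1$. They asked whether
\begin{equation}\label{heat}
\|e^{-t\Delta}f\|_p\le Ce^{-ckt}\|f\|_p,\qquad t>0 .
\end{equation}
This is the \emph{heat-smoothing conjecture}. It implies \eqref{tail} by integration in $t$. Heilman, Mossel and Oleszkiewicz \cite{HMO} proved it for real functions when $k=1$, and for $\{-1,0,1\}$-valued functions for every $k$. Eskenazis and Ivanisvili \cite{EI3} proved a Gaussian version for holomorphic functions. To our knowledge, the general case has remained open even for real functions.

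Inequality \eqref{bern} is the Bernstein--Markov inequality. For scalar functions, Eskenazis and Ivanisvili proved it on the cube \cite{EI1} and in Gauss space \cite{EI2} with $k^{1+\theta_p}$ in place of $k$, where
$$\theta_p=\frac2\pi\arcsin\Big|1-\frac2p\Big|.$$
They conjectured that $\|\nabla P\|_{L^p(\gamma_d)}\le C_p\sqrt{\deg P}\,\|P\|_{L^p(\gamma_d)}$ for all polynomials $P$. By Meyer's theorem, this is equivalent to \eqref{bern} for $L$. Kosov \cite{Ko} confirmed it for even integers $p$.

Our main result is that both conjectures are false.

\begin{theorem}\label{T1}
Let $1<p<2$. There are $c,C>0$ such that, for every sufficiently large integer $k$, there exist $d$ and nonzero functions $f,g:\Omega_d\to\mathbb R$ with spectrum in $[k,2k]$ and
\begin{equation}\label{main}
\|\Delta f\|_p\le\frac{Ck}{\log^2k}\|f\|_p,\qquad \|\Delta g\|_p\ge c\,k\log^2k\,\|g\|_p .
\end{equation}
The same holds for $L$ on $(\mathbb R^d,\gamma_d)$ and for the Laplacian on $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$.

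In particular, none of \eqref{tail}, \eqref{bern} and \eqref{heat} holds with constants depending only on $p$.
\end{theorem}

\begin{remark}
Theorem \ref{T1} and Lemma \ref{local} give the following on both $\mathbb Z^d$ and $\mathbb R^d$. Suppose that $1<p<2$ and that $\widehat f$ is supported where the symbol of $\Delta$ lies in $[\lambda,4\lambda]$. Then neither of Bernstein's inequalities
$$c\lambda\|f\|_p\le\|\Delta f\|_p\le C\lambda\|f\|_p$$
holds with a constant independent of $d$ and $\lambda$. On $\mathbb R^d$ one may fix $\lambda=1$ by dilation.

In Gauss space, Meyer's theorem shows that one of the polynomials $P=g$ and $P=L^{1/2}g$ satisfies $\|\nabla P\|_p\ge c\sqrt k\log k\,\|P\|_p$, although $\deg P\le2k$.
\end{remark}

For vector-valued functions we can determine the optimal orders. Let $X_p$ be the $\ell^p$-sum of all the complex spaces $\ell^p_n/E$, where $E$ is spanned by vectors with entries in $\mathbb Q+i\mathbb Q$. This space is a quotient of $\ell^p$, so it is uniformly convex, UMD and $K$-convex. Define
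$$a_p(k)=\inf_{\spec f\subset[k,\infty)}\frac{\|\Delta f\|_p}{\|f\|_p},\qquad b_p(k)=\sup_{\spec f\subset[0,k]}\frac{\|\Delta f\|_p}{\|f\|_p},$$
where $d$ is arbitrary and $f:\Omega_d\to X_p$ is nonzero.

\begin{theorem}\label{T2}
Let $1<p<\infty$, $p\ne2$. Then for all $k\ge1$, with constants depending only on $p$,
$$a_p(k)\asymp k^{1-\theta_p},\qquad b_p(k)\asymp k^{1+\theta_p}.$$
\end{theorem}

The same space answers the question about the discrete Riesz transforms.

\begin{theorem}\label{T3}
Let $2<p<\infty$, and let $K_p(d)$ be the best constant in \eqref{riesz} for $f:\Omega_d\to X_p$. Then
$$K_p(d)\asymp d^{\frac{p-2}{4(p-1)}}.$$
The lower bound also holds on $\mathbb Z^d$, with the lattice Laplacian and the forward differences in place of $\Delta$ and $D_j$.
\end{theorem}

\begin{remark}
The bounds $a_p(k)\ge ck^{1-\theta_p}$ and $b_p(k)\le Ck^{1+\theta_p}$ follow by the method of \cite{MN,EI1}. The new assertion in Theorem \ref{T2} is that they are attained. For scalar functions we do not claim that the factor $\log^2k$ is optimal, and we do not decide the two conjectures in the range $p>2$.
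\end{remark}

Here is the idea of the proofs. We construct a holomorphic family $Z_\zeta$ of approximate eigenfunctions of $L$ whose $L^p$ norms stay bounded above and below on an entire vertical strip. It is an odd version of the partition function of Derrida's random energy model at complex temperature, in the frozen phase \cite{De,KK}. On one cross-section of the strip, $Z_\zeta$ is exponentially close to a function with spectrum in $[k,2k]$. The maximum principle carries this closeness a distance of order $\log k$ along the strip. Since the eigenvalue is quadratic in $\zeta$, this produces the factor $\log^2k$.

For Theorems \ref{T2} and \ref{T3} we use the fact that each of \eqref{riesz}--\eqref{bern} concerns an operator defined only on a subspace of $L^p$. If the inequality holds with values in $X_p$, an argument going back to Kwapie\'n \cite{Kw} and Maurey \cite{Ma} extends the operator to all of $L^p$. We then show that every extension has large norm.

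Section 2 contains the proof of Theorem \ref{T1}, and Section 3 the proofs of Theorems \ref{T2} and \ref{T3}. Four auxiliary lemmas are proved in Section 4. Constants $c,C$ depend only on $p$, and $p'=p/(p-1)$.

\section{The scalar estimates}

In this section $1<p<2$ and we work in Gauss space. Fix $\frac12<a<b<\frac1p$ and put
$$\Sigma=\{\zeta\in\mathbb C:a\le\Re\zeta\le b\},\qquad \sigma=\frac{a+b}2,\qquad \omega=\frac\pi{b-a}.$$
For $\tau\ge1$ let $N=\lceil\tau e^{\tau^2/2}\rceil$ and define
$$\varphi_\zeta(y)=e^{\zeta\tau(y-\tau)},\qquad Z_\zeta(x)=\sum_{i=1}^N\big(\varphi_\zeta(x_i)-\varphi_\zeta(-x_i)\big),\quad x\in\mathbb R^N .$$
Both $Z_\zeta$ and $LZ_\zeta$ are entire functions of $\zeta$ with values in $L^2(\gamma_N)$, and hence in $L^p(\gamma_N)$.

\subsection{Approximate eigenfunctions}

\begin{lemma}\label{eigen}
There are $c_0,C_0>0$ such that, for all $\tau\ge1$ and $\zeta\in\Sigma$,
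$$c_0\le\|Z_\zeta\|_p\le C_0,\qquad \|LZ_\zeta-\tau^2\zeta(1-\zeta)Z_\zeta\|_p\le C_0|\zeta| .$$
\end{lemma}

\begin{proof}
Let $y$ be a standard Gaussian variable and $s=\tau(y-\tau)$. The density of $s$ is
\begin{equation}\label{density}
\frac\kappa N\,e^{-s-s^2/(2\tau^2)},\qquad \kappa=\frac{N}{\sqrt{2\pi}\,\tau e^{\tau^2/2}}\in\Big[\frac13,1\Big].
\end{equation}
For $h:\mathbb R\to\mathbb C$ write $\mathcal Sh=\sum_{i=1}^N\xi_i$, where
$$\xi_i=h(\tau(x_i-\tau))-h(\tau(-x_i-\tau)).$$
The $\xi_i$ are independent and symmetric. For random signs $\varepsilon_i$, complex numbers $z_i$ and $1\le q\le2$, we have
$$\max_i|z_i|^q\le\E\Big|\sum_i\varepsilon_iz_i\Big|^q\le\sum_i|z_i|^q.$$
Together with \eqref{density}, this gives
\begin{equation}\label{type}
\E\max_i|\xi_i|^q\le\|\mathcal Sh\|_q^q\le2^q\int_{\mathbb R}|h(s)|^qe^{-s}\,ds .
\end{equation}
Apply \eqref{type} to $h\mathbf 1_{(0,\infty)}$ with $q=p$ and to $h\mathbf 1_{(-\infty,0]}$ with $q=2$. Since $\|\cdot\|_p\le\|\cdot\|_2$,
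\begin{equation}\label{split}
\|\mathcal Sh\|_p\le2\Big(\int_0^\infty|h|^pe^{-s}ds\Big)^{1/p}+2\Big(\int_{-\infty}^0|h|^2e^{-s}ds\Big)^{1/2}.
\end{equation}
As $pb<1<2a$, the right side is bounded uniformly in $\zeta\in\Sigma$ for both $h=e^{\zeta s}$ and $h=se^{\zeta s}$. Now $Z_\zeta=\mathcal S(e^{\zeta s})$, and
$$L\varphi_\zeta=(-\zeta^2\tau^2+\zeta\tau y)\varphi_\zeta=\big(\tau^2\zeta(1-\zeta)+\zeta s\big)\varphi_\zeta .$$
Since $L$ commutes with $y\mapsto-y$, we get
$$LZ_\zeta-\tau^2\zeta(1-\zeta)Z_\zeta=\zeta\,\mathcal S(se^{\zeta s}).$$
This proves both upper bounds.

For the lower bound, take $h=e^{\zeta s}$. If $0\le\tau(x_i-\tau)\le1$, then $|\varphi_\zeta(x_i)|\ge1$ and $|\varphi_\zeta(-x_i)|\le e^{-2a\tau^2}\le e^{-1}$, so $|\xi_i|\ge\frac12$. By \eqref{density}, each of these $N$ independent events has probability at least $e^{-3/2}/(3N)$. At least one of them therefore occurs with probability bounded below by an absolute constant. The first inequality in \eqref{type} gives $\|Z_\zeta\|_p\ge c_0$.
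\end{proof}

\subsection{Approximation with prescribed spectrum}
Put
$$\rho(\zeta)=\inf\big\{\|Z_\zeta-F\|_p+\|LZ_\zeta-LF\|_p:\ \spec F\subset[k,2k]\big\}.$$

\begin{lemma}\label{dist}
There is an absolute constant $c_1\in(0,\frac1{10}]$ with the following property. Suppose that $k$ is large, $1\le\tau^2\le c_1k$, and $T=\sqrt{3k/2}\,/\tau$. Then for every $\zeta=\sigma+iv$ with $v\in\mathbb R$,
$$\rho(\zeta)\le C\tau^2|\zeta|^2\exp\big(-c_1k\,e^{-\omega|v-T|}\big).$$
\end{lemma}

\begin{proof}
Let $H_m$ be the Hermite polynomials, so that
$$e^{zy-z^2/2}=\sum_{m\ge0}\frac{z^m}{m!}H_m(y),\qquad LH_m=mH_m,\qquad \|H_m\|_2^2=m!.$$
Let $\Pi_m$ be the projection onto the $m$th eigenspace of $L$. Then $\Pi_mZ_\zeta=0$ for even $m$, while for odd $m$
$$\Pi_mZ_\zeta=2e^{-\zeta\tau^2+\zeta^2\tau^2/2}\,\frac{(\zeta\tau)^m}{m!}\sum_{i=1}^NH_m(x_i).$$
Let $\zeta\in\Sigma$, $u=\Re\zeta$ and $\mu=\tau^2|\zeta|^2$. Since $0<u<1$ and $N\le2e^{\tau^2}$,
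\begin{equation}\label{poisson}
\|\Pi_mZ_\zeta\|_2^2\le4Ne^{2\tau^2(u^2-u)}\,e^{-\mu}\frac{\mu^m}{m!}\le8e^{\tau^2}e^{-\mu}\frac{\mu^m}{m!}.
\end{equation}
The Chernoff bound for the Poisson distribution and the Cauchy--Schwarz inequality provide an absolute $c_1\in(0,\frac1{10}]$ such that, for large $k$,
$$\sum_{m\notin[k,2k]}(1+m)^2e^{-\mu}\frac{\mu^m}{m!}\le e^{-4c_1k}\qquad\text{whenever }\frac{3k}2\le\mu\le\frac{8k}5 .$$
If $\Im\zeta=T$, then $\mu=\frac{3k}2+u^2\tau^2$ lies in this range. Take $F=\sum_{m=k}^{2k}\Pi_mZ_\zeta$ and bound $L^p$ norms by $L^2$ norms. By \eqref{poisson}, for large $k$,
\begin{equation}\label{cross}
\rho(\zeta)\le2\big(8e^{\tau^2-4c_1k}\big)^{1/2}\le e^{-c_1k},\qquad \zeta\in\Sigma,\ \Im\zeta=T .
\end{equation}

The quantity $\rho(\zeta)$ is the norm of the class of $(Z_\zeta,LZ_\zeta)$ in the quotient of $L^p\oplus_1L^p$ by the finite-dimensional subspace $\{(F,LF):\spec F\subset[k,2k]\}$. By Lemma \ref{eigen}, there is $C_1\ge4$ such that $\rho(\zeta)\le C_1\tau^2|\zeta|^2$ on $\Sigma$. Let $\Phi(\zeta)$ be this class divided by $C_1\tau^2\zeta^2$. Then $\Phi$ is holomorphic near $\Sigma$ and $\|\Phi\|\le1$ on $\Sigma$. Since $C_1\tau^2|\zeta|^2\ge1$, estimate \eqref{cross} gives $\|\Phi\|\le e^{-c_1k}$ on the cross-section $\Im\zeta=T$. Lemma \ref{strip} completes the proof.
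\end{proof}

\subsection{Proof of Theorem \ref{T1}}
Let $k$ be large and $\ell=(\log k)/(2\omega)$. We apply Lemma \ref{dist} with two choices of parameters:
\begin{align*}
\text{(i)}\quad&\tau^2=\frac{3k}{2\ell^2},&&T=\ell,&&\zeta=\sigma;\\
\text{(ii)}\quad&\tau^2=c_1k,&&T=\sqrt{\frac{3}{2c_1}},&&\zeta=\sigma+i(T+\ell).
\end{align*}
In both cases $1\le\tau^2\le c_1k$, $|\Im\zeta-T|=\ell$ and $\tau^2|\zeta|^2\le Ck\log^2k$. Hence
$$\rho(\zeta)\le Ck(\log k)^2e^{-c_1\sqrt k}<\frac{c_0}2 .$$
Choose $F$ with spectrum in $[k,2k]$ and $\|Z_\zeta-F\|_p+\|LZ_\zeta-LF\|_p\le c_0/2$. By Lemma \ref{eigen}, $c_0/2\le\|F\|_p\le2C_0$.

In case (i), the same lemma gives
$$\|LF\|_p\le C\tau^2\le\frac{Ck}{\log^2k}.$$
Let $f$ be whichever of $\Re F$ and $\Im F$ has the larger norm.

In case (ii), we have $|\zeta(1-\zeta)|\ge\ell^2$ and $|\zeta|\le C\log k$. Therefore
$$\|LF\|_p\ge c_0c_1k\ell^2-C_0|\zeta|-\frac{c_0}2\ge c\,k\log^2k .$$
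Let $g$ be whichever of $\Re F$ and $\Im F$ gives the larger value of $\|Lg\|_p$.

The real polynomials $f$ and $g$ satisfy \eqref{main} for $L$. Lemma \ref{clt} transfers them to the cube and to the torus. Adding variables on which they do not depend puts them in the same dimension. \qed

\section{The vector-valued estimates}

In this section $p\ne2$ and $\theta=\theta_p\in(0,1)$.

\subsection{Bounds for the Laplacian}
Let $\alpha=\frac\pi2(1-\theta)$. A theorem of Liskevich and Perelmuter \cite{LPe} states that a symmetric Markov semigroup is contractive on complex $L^p$ for complex times $z$ with $|\arg z|\le\arccos|1-\frac2p|=\alpha$. By Lemma \ref{ext}(a), this also holds for $e^{-z\Delta}$ on $L^p(\Omega_d;X_p)$.

Let $\|f\|_p=1$, $G(z)=e^{-z\Delta}f$ and $h=\pi\cot\alpha$. Since $G$ is $2\pi i$-periodic, $\|G\|_p\le1$ on the line $\Re z=h$. The maximum principle in the variable $e^{-z}$ gives
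\begin{equation}\label{schwarz}
\|G(z)\|_p\le e^{-k(\Re z-h)}.
\end{equation}
This holds for $\Re z\ge h$ when $\spec f\subset[k,\infty)$, and for $\Re z\le h$ when $\spec f\subset[0,k]$.

Suppose first that $\spec f\subset[k,\infty)$, and let $t_0=(1+h)/\cos\alpha$. By \eqref{schwarz}, $\|G\|_p\le e^{-k}$ on the arc $|z|=t_0$, $|\arg z|\le\alpha$. Lemma \ref{strip} gives $\|G(t)\|_p\le e^{-1}$ at $t=t_0k^{-(1-\theta)}$. Thus
$$1-e^{-1}\le\|f-e^{-t\Delta}f\|_p\le t\|\Delta f\|_p ,$$
which proves $a_p(k)\ge ck^{1-\theta}$.

Suppose next that $\spec f\subset[0,k]$. By \eqref{schwarz}, $\|G\|_p\le e^{(1+h)k}$ on the unit disc. The map $\xi=(-z)^{1/(1+\theta)}$ sends the part of this disc outside the sector $|\arg z|\le\alpha$ onto a half-disc. The harmonic measure of the semicircle at $\xi$ is at most $C|\xi|$. The two-constants theorem therefore gives
$$\|G(z)\|_p\le\exp\big(Ck|z|^{1/(1+\theta)}\big),\qquad|z|\le1 .$$
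Cauchy's estimate on the circle $|z|=k^{-(1+\theta)}$ yields $b_p(k)\le Ck^{1+\theta}$.

\subsection{Optimality of the exponents}
The next lemma says that a dimension-free multiplier gives rise to a bounded holomorphic function in a sector. Hebisch, Mauceri and Meda \cite{HMM} found a related phenomenon for the Ornstein--Uhlenbeck operator.

\begin{lemma}\label{holo}
Let $J\subset\mathbb N_0$ and $m:J\to\mathbb C$. Suppose that $\|m(\Delta)f\|_p\le M\|f\|_p$ for every $d$ and every $f:\Omega_d\to X_p$ with $\spec f\subset J$. Then $m$ has an extension to $\mathbb N_0$ such that $|m|\le M$ and the function
$$\Psi(\lambda)=e^{-\lambda}\sum_{j\ge0}m(j)\frac{\lambda^j}{j!}$$
satisfies $|\Psi(\lambda)|\le M$ for $|\arg\lambda|\le\pi\theta/2$.
\end{lemma}

\begin{proof}
By Lemma \ref{ext}(b), $m(\Delta)$ extends to an operator of norm at most $M$ on scalar $L^p(\Omega_d)$. Average its conjugates by the translations of the group $\Omega_d$ and by the permutations of coordinates. The result has the form $m_d(\Delta)$, where $m_d=m$ on $J\cap[0,d]$ and $|m_d|\le M$. Along a subsequence, $m_d$ converges pointwise to an extension of $m$.

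Fix $z=u+iv$. For large $d$, define two functions of $y\in\{-1,1\}$ by
$$f_1(y)=1+\frac{zy}{\sqrt d},\qquad g_1=\frac{\overline{f_1}\,|f_1|^{p-2}}{\|f_1\|_p^p}.$$
Then $\E f_1g_1=\|f_1\|_p\|g_1\|_{p'}=1$. Put $\eta=\E[(f_1-1)g_1]$, so that $\E g_1=1-\eta$. Pairing $m_d(\Delta)f_1^{\otimes d}$ with $g_1^{\otimes d}$ gives
\begin{equation}\label{binom}
\Big|\sum_{j=0}^dm_d(j)\binom dj\eta^j(1-\eta)^{d-j}\Big|\le M .
\end{equation}
Since $g_1(y)=1+(\bar z+(p-2)u)y/\sqrt d+O(1/d)$, we have
$$d\eta\longrightarrow\lambda=(p-1)u^2+v^2+i(p-2)uv .$$
The $j$th term in \eqref{binom} is bounded by $MQ^{j+1}/j!$, with $Q$ independent of $d$. Dominated convergence gives $|\Psi(\lambda)|\le M$. As $z$ varies, $\lambda$ fills the closed sector of half-angle $\arctan\frac{|p-2|}{2\sqrt{p-1}}=\frac{\pi\theta}2$.
\end{proof}

We now finish the proof of Theorem \ref{T2}. Walsh functions show that $a_p(k)\le k\le b_p(k)$, so we may assume $k\ge3$. Below, $\lambda$ ranges over the sector in Lemma \ref{holo}.

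\emph{The upper bound for $a_p(k)$.} Since $(1+\Delta)^{-1}$ is a contraction, $\|\Delta f\|_p\le2\|(1+\Delta)f\|_p$. Hence Lemma \ref{holo} applies with $m(j)=1/(j+1)$ for $j\ge k$ and $M=2/a_p(k)\ge1/(k+1)$. Put
$$E(\lambda)=\Psi(\lambda)-\frac{1-e^{-\lambda}}\lambda=e^{-\lambda}\sum_{j<k}\Big(m(j)-\frac1{j+1}\Big)\frac{\lambda^j}{j!}.$$
Since $|E|\le M+2/|\lambda|$, the function $\Phi=E/(3(M+1/\lambda))$ is bounded by $1$. Choose $Q\ge1$ with $Q\cos(\pi\theta/2)\ge3+\log Q$. On the arc $|\lambda|=Qk$,
$$|E(\lambda)|\le(M+1)e^{-Qk\cos(\pi\theta/2)}Q^ke^k\le(k+2)Me^{-2k},$$
so $|\Phi|\le e^{-k}$ there. At $r=Qk(3/k)^\theta\ge1$, Lemma \ref{strip} gives $3|\Phi(r)|\le3e^{-3}<\frac16$. Consequently
$$M\ge|\Psi(r)|\ge\frac1{2r}-\frac16\Big(M+\frac1r\Big).$$
Thus $a_p(k)=2/M\le7r\le Ck^{1-\theta}$.

\emph{The lower bound for $b_p(k)$.} Apply Lemma \ref{holo} with $m(j)=j$ for $j\le k$ and $M=b_p(k)$. Put
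$$E(\lambda)=\Psi(\lambda)-\lambda=e^{-\lambda}\sum_{j>k}(m(j)-j)\frac{\lambda^j}{j!}.$$
The function $\Phi=E/(3(M+\lambda))$ is bounded by $1$. For $j>k$ we have $|m(j)-j|\le2^jM$, and $|\lambda|^j/j!\le(4e)^{-j}$ on the arc $|\lambda|=k/(4e^2)$. So $|\Phi|\le e^{-k}$ on this arc. At $r=\frac k{4e^2}(k/3)^\theta$, Lemma \ref{strip} again gives $3|\Phi(r)|<\frac16$. Hence $M\ge r-\frac16(M+r)$, and $b_p(k)\ge\frac57r\ge ck^{1+\theta}$. \qed

\subsection{The discrete Riesz transforms: upper bound}
From now on $p>2$. Since $\Delta f=\E_\delta[(\sum_j\delta_j)\nabla f]$ and $\|\sum_j\delta_j\|_{p'}\le\sqrt d$, H\"older's inequality gives
\begin{equation}\label{smallt}
\|e^{-t\Delta}\Delta f\|_p\le\sqrt d\,\|\nabla f\|_p .
\end{equation}
For a second estimate we use an identity of Ivanisvili, van Handel and Volberg \cite{IHV}. Let $r=e^{-t}$, and let $\xi_j$ be independent signs with mean $r$. Then
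$$e^{-t\Delta}D_jg(x)=\frac r{1-r^2}\,\E_\xi\big[(\xi_j-r)g(x\xi)\big],$$
as one checks on Walsh functions.

For a scalar function $h(x,\delta)$ put $g_j=\E_\delta(\delta_jh)$ and $U_th=\sum_je^{-t\Delta}D_jg_j$. Apply Jensen's inequality, the change of variables $x\mapsto x\xi$, and then the Marcinkiewicz--Zygmund and Minkowski inequalities. We obtain
$$\|U_th\|_p\le\frac r{1-r^2}\Big\|\sum_j(\xi_j-r)g_j(x)\Big\|_p\le\frac{Cr\|\xi_1-r\|_p}{1-r^2}\Big\|\Big(\sum_j|g_j|^2\Big)^{1/2}\Big\|_p .$$
By Bessel's inequality, the last norm is at most $\|h\|_p$. Also $\|\xi_1-r\|_p^p\le2^{p-2}(1-r^2)$. Hence $\|U_t\|\le Cr(1-r^2)^{-1/p'}\le Ct^{-1/p'}$ for all $t>0$.

By Lemma \ref{ext}(a), this bound also holds with values in $X_p$. Since $D_j^2=D_j$, we have $U_t\nabla f=e^{-t\Delta}\Delta f$. Combining this with \eqref{smallt} and the formula $\Delta^{1/2}=\pi^{-1/2}\int_0^\infty e^{-t\Delta}\Delta\,t^{-1/2}dt$, we get
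$$K_p(d)\le C\int_0^\infty\min\big(\sqrt d,\,t^{-1/p'}\big)\frac{dt}{\sqrt t}\le Cd^{\frac12-\frac{p'}4}=Cd^{\frac{p-2}{4(p-1)}} .$$

\subsection{The discrete Riesz transforms: lower bound}
Write $K=K_p(d)$. Testing on $x_1$ gives $K\ge1$, so we may assume that $d$ is large. By Lemma \ref{ext}(b), the map $\nabla f\mapsto\Delta^{1/2}f$ extends to an operator on scalar functions
$$T:L^p(\Omega_d\times\Omega_d)\to L^p(\Omega_d),\qquad\|T\|\le K.$$
By averaging, we may assume that $T$ commutes with translations in $x$ and is equivariant under simultaneous permutations of the coordinates of $x$ and $\delta$. The operators $T_jg=T(\delta_jg)$ are then Walsh multipliers, and
$$\sum_jT_jD_j=\Delta^{1/2}.$$
Write $\mathbf 1=(1,\dots,1)$. If all the $g_j$ depend only on the same $s$ coordinates, then so does $\sum_jT_jg_j$, and therefore
\begin{equation}\label{point}
\Big|\sum_jT_jg_j(\mathbf 1)\Big|\le2^{s/p}K\Big\|\sum_j\delta_jg_j\Big\|_p .
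\end{equation}

We test on indicators of subcubes, as in Lamberton's example in \cite{LP1}. Let $\chi_B$ be the indicator of $\{x:x_i=1\text{ for }i\in B\}$, and fix $B$ with $|B|=s$. For $j\in B$ put $\chi_B^j(x)=\chi_B(x^{(j)})$ and
$$u=T_j\chi_{B\setminus\{j\}}(\mathbf 1),\qquad v=T_j\chi_B^j(\mathbf 1).$$
By symmetry, $u$ and $v$ depend only on $s$. We have $D_j\chi_B=\frac12\chi_{B\setminus\{j\}}-\chi_B^j$ for $j\in B$, and $D_j\chi_B=0$ for $j\notin B$. Thus
\begin{equation}\label{uv}
s\Big(\frac u2-v\Big)=\Delta^{1/2}\chi_B(\mathbf 1)=2^{-s}\sum_{A\subset B}\sqrt{|A|}\ge\frac{\sqrt s}2 .
\end{equation}

The functions $\chi_B^j$, $j\in B$, have disjoint supports, so \eqref{point} gives $s|v|\le Ks^{1/p}$. Next take a set $B'$ with $|B'|=s-1$. Let $g_j=\chi_{B'}$ for $j\notin B'$ and $g_j=0$ otherwise. Then \eqref{point} and Khintchine's inequality give
$$(d-s+1)|u|\le K\sqrt{p(d-s+1)}.$$
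For $s\le d/2$, it follows from \eqref{uv} that
$$\sqrt s\le CK\Big(\frac s{\sqrt d}+s^{1/p}\Big).$$
Choose $s=\lceil d^{p'/2}\rceil$, which is at most $d/2$ for large $d$. The two terms on the right are then comparable, and
$$K\ge cs^{\frac12-\frac1p}\ge cd^{\frac{p-2}{4(p-1)}}.$$
Lemma \ref{local} transfers this bound to $\mathbb Z^d$. This proves Theorem \ref{T3}. \qed

\section{Appendix}

The four lemmas below are standard in nature. We include proofs of the forms used above.

\begin{lemma}\label{strip}
Let $\Phi$ be a Banach-valued function that is holomorphic near the strip $a\le\Re\zeta\le b$, and let $A\ge0$. Suppose that $\|\Phi\|\le1$ on the strip and $\|\Phi\|\le e^{-A}$ on its cross-section $\Im\zeta=T$. Then, with $\sigma=\frac{a+b}2$ and $\omega=\frac\pi{b-a}$,
$$\|\Phi(\sigma+iv)\|\le\exp\big(-Ae^{-\omega|v-T|}\big).$$
Similarly, suppose that $\Phi$ is holomorphic near the sector $\{\lambda\ne0:|\arg\lambda|\le\phi\}$, that $\|\Phi\|\le1$ there, and that $\|\Phi\|\le e^{-A}$ on the arc $|\lambda|=r_0$. Then for $r>0$,
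$$\|\Phi(r)\|\le\exp\big(-A\min(r/r_0,r_0/r)^{\pi/(2\phi)}\big).$$
\end{lemma}

\begin{proof}
By symmetry we may assume $v\ge T$. On the half-strip $\Im\zeta\ge T$, consider the bounded function $\Phi(\zeta)\exp(Ae^{i\omega(\zeta-\sigma-iT)})$. The exponential factor has modulus $1$ on the two vertical sides and modulus at most $e^A$ on the base. By the Phragm\'en--Lindel\"of principle, the product has norm at most $1$. Evaluating at $\sigma+iv$ proves the first claim. The substitution $\lambda=e^{i\zeta}$ gives the second.
\end{proof}

\begin{lemma}\label{clt}
Let $F$ be a real polynomial on $(\mathbb R^N,\gamma_N)$ with $\spec F\subset J$. There are real functions $f_n$ on $\Omega_{Nn}$ such that $\spec f_n\subset J$, $\|f_n\|_p\to\|F\|_p$ and $\|\Delta f_n\|_p\to\|LF\|_p$. The same holds on $\mathbb T^{Nn}$ with normalized measure.
\end{lemma}

\begin{proof}
For $i\le N$ and $j\le n$, let $\eta_{ij}=x_{ij}$ on the cube and $\eta_{ij}=\sqrt2\cos x_{ij}$ on the torus. Define $h_{m,i}$ by
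$$\sum_m\frac{z^m}{m!}h_{m,i}=\prod_{j=1}^n\Big(1+\frac{z\eta_{ij}}{\sqrt n}\Big).$$
Then $\Delta h_{m,i}=mh_{m,i}$. As a formal power series, the product equals
$$\exp\Big(\sum_{r\ge1}(-1)^{r-1}\frac{z^r}rS_{r,i}\Big),\qquad S_{r,i}=n^{-r/2}\sum_j\eta_{ij}^r.$$
So $h_{m,i}$ is a polynomial in $S_{1,i},\dots,S_{m,i}$ whose coefficients do not depend on $n$. As $n\to\infty$, the vector $(S_{1,i})_{i\le N}$ converges in law to $\gamma_N$. Also $S_{2,i}\to1$ and $S_{r,i}\to0$ for $r\ge3$, in probability. Every moment of each of these variables is bounded in $n$.

Define $f_n$ by replacing $\prod_iH_{m_i}(x_i)$ with $\prod_ih_{m_i,i}$ in the Hermite expansion of $F$. Then $(f_n,\Delta f_n)$ converges in law to $(F,LF)$, and uniform integrability gives convergence of the norms.
\end{proof}

On $\mathbb Z^d$ let $\partial_jF(n)=F(n+e_j)-F(n)$ and $\Delta_{\mathbb Z}=\sum_j\partial_j^*\partial_j$. Fix a Schwartz function $\chi$ on $\mathbb R^d$ with $\|\chi\|_p=1$ and $\widehat\chi$ compactly supported.

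\begin{lemma}\label{local}
For a Banach-valued function $f$ on $\Omega_d$, put
$$\widetilde f(n)=f((-1)^{n_1},\dots,(-1)^{n_d}),\qquad f_\epsilon(n)=\epsilon^{d/p}\chi(\epsilon n)\widetilde f(n).$$
As $\epsilon\to0$, we have $\|\sum_j\delta_j\partial_jf_\epsilon\|_p\to2\|\nabla f\|_p$ and
$$\|\Delta_{\mathbb Z}^\beta f_\epsilon\|_p\to4^\beta\|\Delta^\beta f\|_p,\qquad\beta\in\{0,\tfrac12,1\}.$$
If $\spec f\subset[k,2k]$ and $\epsilon$ is small, the symbol of $\Delta_{\mathbb Z}$ lies in $[3k,12k]$ on the support of $\widehat{f_\epsilon}$.

For a trigonometric polynomial $f$ on $\mathbb T^d$, the functions $f_\epsilon(x)=\epsilon^{d/p}\chi(\epsilon x)f(x)$ on $\mathbb R^d$ satisfy $\|f_\epsilon\|_p\to\|f\|_p$ and $\|\Delta f_\epsilon\|_p\to\|\Delta f\|_p$. The support assertion holds with $[3k/4,3k]$.
\end{lemma}

\begin{proof}
Riemann sums over the cosets of $2\mathbb Z^d$ give $\|f_\epsilon\|_p\to\|f\|_p$. If $W$ is convolution with an $\ell^1$ kernel, then
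$$\big\|Wf_\epsilon-\epsilon^{d/p}\chi(\epsilon\,\cdot)W\widetilde f\big\|_p\to0.$$
Indeed, this is clear for translations, and the general case follows by dominated convergence. The operator $\Delta_{\mathbb Z}^{1/2}=c\int_0^\infty(I-e^{-t\Delta_{\mathbb Z}})t^{-3/2}dt$ has an $\ell^1$ kernel. Moreover, $\partial_j\widetilde f=-2\widetilde{D_jf}$ and $\Delta_{\mathbb Z}\widetilde f=4\widetilde{\Delta f}$. This proves the limits on $\mathbb Z^d$. On $\mathbb R^d$, use averaging over periods and the Leibniz rule. In both cases, multiplication by $\chi(\epsilon\,\cdot)$ moves frequencies by $O(\epsilon)$.
\end{proof}

\begin{lemma}[cf.\ \cite{Kw,Ma}]\label{ext}
Let $\Omega$ and $\Omega'$ be finite probability spaces, let $S\subset L^p(\Omega')$ be a subspace, and let $T:S\to L^p(\Omega)$ be linear. Let $M$ be the norm of $T\otimes I$ from $S\otimes X_p\subset L^p(\Omega';X_p)$ to $L^p(\Omega;X_p)$.
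\begin{itemize}
\item[(a)] If $S=L^p(\Omega')$, then $M\le\|T\|$.
\item[(b)] In general, $T$ extends to $L^p(\Omega')$ with norm at most $M$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) holds for $\ell^p$ by Fubini's theorem. It passes to quotients by lifting the values of a function.

For (b), note that $X_p$ contains every quotient of $\ell^p_n$ almost isometrically, so the bound $M$ holds for all such quotients. For $u=u(x',x)\in S\otimes L^{p'}(\Omega)$ define
$$\Lambda(u)=\E_x\big[T(u(\cdot,x))(x)\big].$$
The dual of the projective tensor product $L^p(\Omega')\otimes_\pi L^{p'}(\Omega)$ is the space of operators from $L^p(\Omega')$ to $L^p(\Omega)$. By the Hahn--Banach theorem, it suffices to show that
$$|\Lambda(u)|\le M\sum_{l=1}^n\|f_l\|_p\|g_l\|_{p'}\qquad\text{whenever }u=\sum_{l=1}^nf_l\otimes g_l .$$
Here the $f_l$ need not belong to $S$.

Discard the zero terms and rescale so that $\|f_l\|_p^p=\|g_l\|_{p'}^{p'}$. The functions $\mathbf f=(f_l):\Omega'\to\ell^p_n$ and $\mathbf g=(g_l):\Omega\to\ell^{p'}_n$ then satisfy $\|\mathbf f\|_p\|\mathbf g\|_{p'}=\sum_l\|f_l\|_p\|g_l\|_{p'}$. Let $X$ be the quotient of $\ell^p_n$ by the annihilator of all the vectors $\mathbf g(x)$, and let $F$ be the image of $\mathbf f$ in $X$. The vectors $\mathbf g(x)$ span $X^*$, and $\langle F(\cdot),\mathbf g(x)\rangle=u(\cdot,x)\in S$. Hence $F\in S\otimes X$, and
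\[
|\Lambda(u)|=\big|\E_x\langle(T\otimes I)F(x),\mathbf g(x)\rangle\big|\le M\|\mathbf f\|_p\|\mathbf g\|_{p'} .\qedhere
\]
\end{proof}

\end{document}
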